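# Hermite Gabor systems are frames on every lattice of density at least 12

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $n$-th Hermite function generates a Gabor frame on every lattice of density at least $12$, for every $n$. In particular its frame set contains the region $ab\le 1/12$. The largest region of this form known before was $ab\le n^{-2/3-\eta}$, for large $n$. The statement is false with $6$ in place of $12$. We also prove the frame property when $ab<1/2$ and $\min\{a,b\}\le\frac16\sqrt{\pi/(n+1)}$, and show that the constant $\frac16$ is asymptotically sharp. The main tool is a 2-adic count of zeros on an elliptic curve.

## 1. Introduction

Let $h_n(t)=c_n(-1)^ne^{\pi t^2}\frac{d^n}{dt^n}e^{-2\pi t^2}$ be the normalized Hermite function. For a lattice $\Lambda\subset\mathbb R^2$ put
$$\mathcal G(h_n,\Lambda)=\{e^{2\pi iyt}h_n(t-x):(x,y)\in\Lambda\},\qquad \mathcal G_n(a,b)=\mathcal G(h_n,a\mathbb Z\times b\mathbb Z).$$
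The *area* of a lattice is the area of a fundamental domain, and its *density* is the reciprocal of the area.

**Previous results.**

- Gröchenig and Lyubarskii [5] proved that $\mathcal G(h_n,\Lambda)$ is a frame for $L^2(\mathbb R)$ if the density exceeds $n+1$.
- Faulhuber, Shafkulovska and Zlotnikov [2] proved that, for fixed $\eta,\delta,\rho>0$ and large $n$, the system $\mathcal G_n(a,b)$ is a frame in the region
$$\{ab\le n^{-2/3-\eta}\}\ \cup\ \{ab\le\tfrac12-\rho,\ \min\{a,b\}\le n^{-1/2-\delta}\}.\tag{1}$$
- Faulhuber and Petersen [1] determined the frame set of $h_1$. Extending their method, Lemvig [9] showed that $\mathcal G_n(a,b)$ with $ab<1$ is a frame unless $ab=p/q$ with $q-p\le n$. For $n\ge1$, Liehr, Shafkulovska and Taylor [10] treated arbitrary lattices of density $q/p$, in lowest terms, with $q\ge np+2$.
- There are no frames on $ab=1/2$ for odd $n$ [11]. There are non-frame points on $ab=1/3$ for all $n\ge2$, and on $ab=1/4$ for odd $n\ge3$ [7].

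These results leave open, for example, all the hyperbolas $ab=1/q$ with $5\le q\le n^{2/3}$. For a general polynomial of degree $n$ times a Gaussian, the threshold $n+1$ is sharp [15]. We show that for Hermite functions the threshold is bounded.

**Theorem 1.**

(a) For every $n\ge0$ and every lattice $\Lambda$ of density at least $12$, the system $\mathcal G(h_n,\Lambda)$ is a frame. In particular, $\mathcal G_n(a,b)$ is a frame whenever $ab\le1/12$.

(b) If $n\equiv5\pmod 6$ and $\Lambda$ is hexagonal of density $6$, then $\mathcal G(h_n,\Lambda)$ is not a frame.

**Theorem 2.**

(a) For every $n\ge0$, the system $\mathcal G_n(a,b)$ is a frame if $ab<\frac12$ and $\min\{a,b\}\le\frac16\sqrt{\pi/(n+1)}$.

(b) As $n\to\infty$, there are non-frame pairs with $ab=\frac13$ and $b=(\frac16+o(1))\sqrt{\pi/n}$.

Thus both parts of (1) are enlarged, and the conclusions hold for all $n$. The optimal density threshold over all lattices and all $n$ lies between $6$ and $12$. We do not determine it, and we obtain no explicit frame bounds.

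**Method.** A non-frame lattice of density $q/p$ produces a meromorphic theta function with $q$ more poles than zeros. It has at most $p$ distinct poles, and its principal parts are pure powers. We give $\mathbb C$ a 2-adic absolute value and show that, in a 2-adic disc about any pole, the poles outnumber the zeros by a bounded amount. This bounds $q/p$.

Lemma 3 is the Wronskian argument of [1, 9], adapted to arbitrary lattices. Lemma 6 uses the logarithmic-derivative device of the Mason–Stothers theorem. Proposition 9 uses Hurwitz series and was suggested by Katz's divisibility results [8]. The case division in Section 5 is modelled on the Lubin–Katz canonical subgroup.

## 2. From non-frames to theta functions

Identify $(x,y)\in\mathbb R^2$ with $x-iy$. Let $\mathcal F^\infty$ be the space of entire functions with $\sup|F(z)|e^{-\pi|z|^2/2}<\infty$. The operators
$$\beta_uF(z)=e^{\pi\bar uz-\pi|u|^2/2}F(z-u)$$
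are isometries of $\mathcal F^\infty$, and $\beta_u\beta_{u'}=e^{\pi i\operatorname{Im}(\bar uu')}\beta_{u+u'}$. The Bargmann transform maps the modulation space $M^\infty$ onto $\mathcal F^\infty$. It maps $h_n$ to a multiple of $Z(z)=z^n$, and time-frequency shifts to unimodular multiples of the $\beta_u$ (see [3]).

Call a lattice $\Gamma$ *dependent* if $\sum_{\gamma\in\Gamma}c_\gamma\beta_\gamma Z=0$ for some nonzero bounded family $(c_\gamma)$. Any lattice containing a dependent lattice is dependent.

Gröchenig's theorem [4] says that, for a window in $M^1$, the frame property is equivalent to injectivity of the coefficient operator on $M^\infty$. It is also equivalent to injectivity on $\ell^\infty$ of the synthesis operator of the adjoint lattice. If $\Lambda$ has density $D$, its adjoint lattice is $D\Lambda$, which has area $D$. So the following are equivalent:

1. $\mathcal G(h_n,\Lambda)$ is not a frame.
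2. The space $\mathcal N=\{F\in\mathcal F^\infty:(\beta_\lambda F)^{(n)}(0)=0\text{ for all }\lambda\in\Lambda\}$ is nonzero.
3. The lattice $D\Lambda$ is dependent.

*Proof of Theorem 1(b).* Let $\Gamma$ be hexagonal of area $6$, and put $\Theta=\sum_{\gamma\in\Gamma}\beta_\gamma Z$. The area is even, so $\beta_\gamma\Theta=\Theta$ for all $\gamma\in\Gamma$. If $\Theta\ne0$, the argument principle shows that it has exactly six zeros modulo $\Gamma$.

We have $\Theta(e^{\pi i/3}z)=e^{\pi in/3}\Theta(z)$, so $\Theta$ is odd and vanishes to order at least $5$ at $0$. Also $\Theta(\gamma/2)=(\beta_\gamma\Theta)(\gamma/2)=\Theta(-\gamma/2)$, so $\Theta$ vanishes at the three half-periods. This gives eight zeros. Hence $\Theta=0$, and $\Gamma$ is dependent. ∎

**Lemma 3.** If $\Lambda$ has density $D>1$ and $\mathcal G(h_n,\Lambda)$ is not a frame, then $D=q/p$ with $p,q$ coprime and $q-p\le n$.

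*Proof.* Let $F_1,\dots,F_N\in\mathcal N$ be linearly independent, with Wronskian $W\ne0$. The Wronskian of the functions $\beta_uF_j$ is $e^{N(\pi\bar uz-\pi|u|^2/2)}W(z-u)$. Cauchy's estimates at $z=0$ therefore give $|W(u)|\le Ce^{N\pi|u|^2/2}$.

For $\lambda\in\Lambda$, the span of the $\beta_\lambda F_j$ has a basis with vanishing orders $k_0<\dots<k_{N-1}$ at $0$, none equal to $n$. So $W$ vanishes at $-\lambda$ to order $\sum(k_i-i)\ge N-n$. Jensen's formula gives $(N-n)D\le N$.

Hence $\mathcal N$ is finite-dimensional, and we take $N=\dim\mathcal N$. Two generators of $\Lambda$ act on $\mathcal N$ with commutator $e^{\pm2\pi i/D}$. Taking determinants gives $N/D\in\mathbb Z$. Thus $D=q/p$ with $q\mid N$, and $q\le N\le nq/(q-p)$. ∎

For functions on $\mathbb C$ define
$$T_u\phi(w)=e^{\pi\bar uw+\pi|u|^2/2}\phi(w+u),\qquad\text{so that}\quad T_uT_{u'}=e^{-\pi i\operatorname{Im}(\bar uu')}T_{u+u'}.$$
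Let $\Omega\subset\Gamma$ be lattices, where $\Omega$ has integer area $q$ and index $p$ in $\Gamma$. The operators $T_\omega$, $\omega\in\Omega$, commute. A nonzero meromorphic function $\phi$ on $\mathbb C$ is *polar for* $(\Omega,\Gamma)$ if:

- it is an eigenfunction of every $T_\omega$, $\omega\in\Omega$;
- it is holomorphic off $\Gamma$, and for each $\gamma\in\Gamma$ there is a constant $c_\gamma$ with $T_\gamma\phi(w)=c_\gamma w^{-n-1}+O(1)$ as $w\to0$.

If $\phi$ is polar, so is $T_\gamma\phi$ for every $\gamma\in\Gamma$.

**Lemma 4.** If $\Gamma$ is dependent, then a polar function exists for every sublattice $\Omega$ of integer area.

*Proof.* Choose a basis $\omega_1,\omega_2$ of $\Omega$ and representatives $\gamma_1,\dots,\gamma_p$ of $\Gamma/\Omega$. Put $U^k=\beta_{\omega_1}^{k_1}\beta_{\omega_2}^{k_2}$ for $k\in\mathbb Z^2$. The dependence relation can be written $\sum_{j,k}c_{j,k}U^k\beta_{\gamma_j}Z=0$. Define
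$$\Theta_j(\theta,z)=\sum_ke^{-2\pi ik\cdot\theta}\,U^k\beta_{\gamma_j}Z(z),\qquad \hat c_j(\theta)=\sum_kc_{j,k}e^{2\pi ik\cdot\theta}.$$
The $\Theta_j$ are smooth in $\theta\in\mathbb R^2/\mathbb Z^2$, and the $\hat c_j$ are distributions. Applying each $U^l$ to the relation shows that $\sum_j\hat c_j\,\Theta_j(\cdot,z)=0$ for every $z$.

Suppose the entire functions $\Theta_j(\theta,\cdot)$ were linearly independent for every $\theta$. Near each $\theta$, some matrix $(\Theta_j(\theta,z_i))_{i,j}$ would then have a smooth inverse, forcing all $\hat c_j=0$. So $\sum_jd_j\Theta_j(\theta,\cdot)=0$ for some $\theta$ and some $(d_j)\ne0$.

Put $JF(w)=\overline{F(w)}e^{-\pi|w|^2}$ and
$$K(w)=w^{-n-1}e^{-\pi|w|^2}\sum_{j=0}^n\frac{(\pi|w|^2)^j}{j!}.$$
Direct computation gives $T_{-u}J=J\beta_u$, and $\bar\partial K=-\frac{\pi^{n+1}}{n!}JZ$ off $0$. Also $K=w^{-n-1}+O(1)$ at $0$. Define
$$\phi=\sum_{j,k}\bar d_j\,e^{2\pi ik\cdot\theta}\,T_{-\omega_1}^{k_1}T_{-\omega_2}^{k_2}T_{-\gamma_j}K .$$
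By Gaussian decay, the series and its derivatives converge locally uniformly off $\Gamma$. There $\bar\partial\phi$ is a multiple of $J(\sum d_j\Theta_j)=0$. By construction $\phi$ is an eigenfunction of the $T_\omega$ and has the required principal parts, not all zero. ∎

Let $\phi$ be polar. Write $\partial=d/dw$, $L=\partial\phi/\phi$ and $L_\gamma=\partial(T_\gamma\phi)/T_\gamma\phi$. With the additive function $\eta(\gamma)=\pi\bar\gamma$, we have
$$L_\gamma(w)=L(w+\gamma)+\eta(\gamma),\qquad L_\omega=L\quad(\omega\in\Omega).\tag{2}$$
The form of the principal parts gives
$$wL_\gamma(w)+n+1=O(w^{n+1})\quad\text{if }\gamma\text{ is a pole of }\phi.\tag{3}$$
The argument principle on $E=\mathbb C/\Omega$ gives
$$\sum_{P\in E}\operatorname{ord}_P\phi=-q.\tag{4}$$

## 3. Counting zeros 2-adically

The fields $\mathbb C$ and $\mathbb C_2$ are abstractly isomorphic. Fix an isomorphism. It gives $\mathbb C$ a complete valuation $v$ with $v(2)=1$. **In Sections 3–5, $|c|$ means $2^{-v(c)}$.** Let $\mathcal O$ be the valuation ring and $\mathbf k$ its residue field, which has characteristic $2$.

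### Power series

Let $\mathcal A$ be the ring of series $F=\sum F_kt^k$ converging on $|t|<1$, and let $\mathcal M$ be its fraction field. For $0<r<1$, the norm $|F|_r=\max|F_k|r^k$ is multiplicative and extends to $\mathcal M$. Let $\nu_r(F)$ be the number of zeros minus the number of poles in $|t|\le r$, with multiplicity. Let $\|F\|$ and $\nu(F)$ be the limits of $|F|_r$ and $\nu_r(F)$ as $r\to1$, when they exist.

We use these standard facts [12, Ch. 6].

- $\log|F|_r$ is a continuous piecewise linear function of $\log r$, with right slope $\nu_r(F)$.
- For a Laurent series converging on $0<|t|\le r$, the number $\nu_r(F)$ is the largest $k$ maximizing $|F_k|r^k$.
- An element of $\mathcal M$ without poles lies in $\mathcal A$.
- For $F\in\mathcal A$ we have $\|F\|=\sup|F_k|$. If this supremum is attained, $\nu(F)$ is the smallest index attaining it.
- If $\|F\|>\|H\|$, then $\nu(F+H)=\nu(F)$.

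### Models

A *model* of $E$ is a Weierstrass equation for $E$,
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in\mathcal O.$$
It need not be minimal. Its invariant differential is $\kappa\,dw$ for some $\kappa\neq0$. When working in a model, we rename $\kappa w$ as $w$. This preserves the form of the principal parts and of (2)–(4).

Put $t=-x/y$, and let a prime denote $d/dt$. We identify meromorphic germs at $0$ with their Laurent series in $t$. We use the following facts about the formal group [13, Ch. IV and Prop. VII.2.2]; their proofs hold over any complete non-archimedean field.

- The series $t^2x$, $-t^3y$ and $w'$ lie in $1+t\mathcal O[[t]]$.
- The set $X=\{0\}\cup\{P\in E:|x(P)|>1\}$ is a subgroup. The coordinate $t$ identifies it with the disc $|t|<1$, with a group law $\oplus$ given by a power series over $\mathcal O$.
- The series $w\in\mathcal A$ is a homomorphism for $\oplus$. In particular, it vanishes at the torsion points of $X$.

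An elliptic function $F$ is a rational function of $x,y$, so it defines an element of $\mathcal M$. The orders of $F$ and the residues of $F\,dw$ at points of $X$ are unchanged by this identification. Translation by $P\in X$ becomes $t\mapsto t\oplus t(P)$.

Define $\xi\in\mathcal A$ by $\xi'=xw'-t^{-2}$ and $\xi(0)=0$. This is possible because $x\,dw$ has no residue. For a polar function $\phi$, put
$$f=\prod_{P\in X}(t-t(P))^{\operatorname{ord}_P\phi},\qquad d(\phi)=-\nu(f).$$
Thus $d(\phi)$ is the excess of poles over zeros in $X$. At most $p$ cosets of $X$ contain a pole of $\phi$. By (4),
$$d(T_\gamma\phi)\ge q/p\quad\text{for some }\gamma\in\Gamma.\tag{5}$$
Our task is to bound $d$ independently of $n$.

**Lemma 5.** The series $L$ lies in $\mathcal M$. More precisely,
$$L=\frac{\partial f}{f}+\psi,\qquad \psi=Aw+B+q\xi+\psi_0,$$
with $A,B\in\mathbb C$ and $\psi_0\in\mathcal O[[t]]$. In particular $\|L-(Aw+B+q\xi)\|\le1$.

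*Proof.* For $P\ne0$, write $-P=(x_0,y_0)$ and put $R_P=(y-y_0)/(x-x_0)$. The differential $R_P\,dw$ has simple poles at $P$ and $0$, with residues $1$ and $-1$, and no other poles.

If $P\notin X$, then $x_0,y_0\in\mathcal O$, so $\|R_P\|\le1$. If $P\in X$, then $|y_0|=|x_0|^{3/2}>1$. In this case we replace $R_P$ by
$$R_P-\frac{y_0}{x_0}=\frac{x_0y-y_0x}{x_0(x-x_0)},$$
which also has norm at most $1$.

Let $R=\sum_{P\ne0}(\operatorname{ord}_P\phi)R_P$, and let $\zeta$ be the Weierstrass zeta function. By (2) and (4), $L+q\zeta-R$ is entire and has an elliptic derivative. So it is affine in $w$. The germ $\zeta-1/t+\xi$ is also affine in $w$, since $x-\wp$ is constant. Hence
$$L=Aw+B+q\xi+R-q/t .$$
The element $\psi_0=R-q/t-\partial f/f$ of $\mathcal M$ has norm at most $1$. Its possible poles are simple and their residues cancel. So $\psi_0\in\mathcal O[[t]]$. ∎

**Lemma 6.** Put $G=wL+n+1\in\mathcal M$. Then $fG$ is a nonzero element of $\mathcal A$. Consequently $\nu_r(G)\ge-\nu_r(f)$ for all $r$, and $d(\phi)\le\nu(G)$.

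*Proof.* We have $G\ne0$, since $L=-(n+1)/w$ would contradict (2). By Lemma 5, the poles of $G$ are simple and lie among the zeros and poles of $f$. It therefore suffices to show that $G$ vanishes to order at least $n+1$ at each pole of $f$.

Let $t_0$ be such a pole, corresponding to $\gamma\in\Gamma$. Then $p\gamma\in\Omega$. By (2), the function $F(w)=L(pw)-pL(w)$ is elliptic, and
$$F(w+\gamma)=L(pw)-pL_\gamma(w).$$
Let $[p]$ denote multiplication by $p$ in the formal group. The identity $F(t)=L([p]t)-pL(t)$ holds for Laurent series, hence in $\mathcal M$. Since $[p]t_0=0$, substitution gives
$$F(t\oplus t_0)=L([p]t)-pL(t\oplus t_0).$$
Comparing the two displays shows that $L(t\oplus t_0)$ is the Laurent series of $L_\gamma$. Also $w(t\oplus t_0)=w(t)$. By (3), $G(t\oplus t_0)=O(t^{n+1})$. ∎

## 4. Bounds for the excess

We first use models of the form
$$y^2+a_1xy+a_3y=x^3,\qquad \varepsilon:=\min\{v(a_1),v(a_3)\}\in[\tfrac12,1).\tag{6}$$
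Put $\rho=2^{1-\varepsilon}>1$.

**Lemma 7.** In a model (6), $\|w\|=\rho$ and $\|\xi\|\le\rho$. Moreover $\nu(w)=2$ if $v(a_1)=\varepsilon$, and $\nu(w)=4$ otherwise.

*Proof.* The function $s=-1/y$ satisfies $s=t^3+a_1ts+a_3s^2$. Also $x=t/s$ and $w'=(1-a_1t-2a_3s)^{-1}$. Solving the quadratic gives
$$w'=\big((1-a_1t)^2-4a_3t^3\big)^{-1/2},\qquad xw'=\frac{1+(1-a_1t)w'}{2t^2}.\tag{7}$$
Therefore
$$w=\sum_{i,j\ge0}\binom{2j}{j}\binom{2j+i}{i}a_1^ia_3^j\frac{t^{i+3j+1}}{i+3j+1},$$
$$\xi=\sum_{i\ge0,\ j\ge1}\binom{2j-1}{j}\binom{2j+i-1}{i}a_1^ia_3^j\frac{t^{i+3j-1}}{i+3j-1}.$$

Write a term of either sum as $Ca_1^ia_3^jt^k/k$, and put $\sigma=v(k)$. We claim that its coefficient has valuation at least $\varepsilon-1$. This is clear for odd $k$. For even $k$, the number $i+j$ is odd, and since $\varepsilon\ge\frac12$ it suffices to check that
$$i+j+2v(C)\ge2\sigma-1 .$$

- In $w$ with $j=0$, we have $i\ge2^\sigma-1\ge2\sigma-1$.
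- In $w$ with $j\ge1$, the integer $C$ is even, and $i+j\ge\lceil(2^\sigma-1)/3\rceil\ge2\sigma-3$.
- In $\xi$, the odd number $i+j$ is at least $(k+1)/3$. It is thus at least $2\sigma-1$, except when $k=8$ and $(i,j)=(0,3)$. In that case $C=10$ is even.

This proves the claim. The remaining assertions follow from the first coefficients:
$$w=t+\frac{a_1}2t^2+\frac{a_1^2}3t^3+\frac{a_1^3+2a_3}4t^4+\cdots,\qquad \xi=\frac{a_3}2t^2+\frac{2a_1a_3}3t^3+\frac{3a_1^2a_3}4t^4+\cdots.\tag{8}$$
∎

**Proposition 8.** Suppose that $q$ is odd and that the model (6) has $v(a_3)=\varepsilon$. Then every polar function satisfies $d(\phi)\le\nu(w)+4$.

*Proof.* The coefficients of $t^2$ and $t^4$ in $w$ and $\xi$ form a $2\times2$ matrix with entries of absolute value at most $\rho$. By (8), its determinant is $a_3(a_1^3-a_3)/4$, which has absolute value $\rho^2$.

Since $|q|=1$, one of the corresponding two coefficients of $Aw+q\xi$ has absolute value $\rho\max\{|A|,1\}$. By Lemma 7, no coefficient is larger. So $\psi_1=Aw+B+q\xi$ satisfies $\|\psi_1\|>1$ and $\nu(\psi_1)\le4$.

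By Lemma 5, $\|G-w\psi_1\|\le\rho<\|w\psi_1\|$. Lemma 6 now gives $d(\phi)\le\nu(G)=\nu(w)+\nu(\psi_1)$. ∎

**Proposition 9.** Suppose that the model (6) has $v(a_1)=\frac12$, and that the polar function $\phi$ has no pole in $X\setminus\{0\}$. Then $d(\phi)\le12$.

*Proof.* Suppose $d(\phi)\ge13$. Then $0$ is a pole, $n\ge12$, and $\nu_r(f)\le-13$ for every $r$.

*Step 1: $G$ is small.* We have $\|w\|=\sqrt2$, $\|\xi\|\le\sqrt2$ and $\nu(w)=2$. If $\|Aw+B\|>\sqrt2$, then $\nu(G)=\nu(w)+\nu(Aw+B)\le4$, contradicting Lemma 6. Hence $\|G\|\le2$.

By Lemma 6, $\nu_r(G)\ge13$ for all $r$, so $|G|_r\le2r^{13}$. From now on fix $r=2^{-1/4}$. Then $|w|_r=\sqrt2\,r^2$, and
$$r\,|G/w|_r\le2^{-5/2}.\tag{9}$$

*Step 2: factorization.* The series $fw^{n+1}$ lies in $\mathcal A$ and is nonzero at $0$. By Weierstrass preparation, $fw^{n+1}=QU$. Here $Q$ is a polynomial with all its roots in $|t|\le r$, and $U$ is analytic and invertible on that closed disc. Define the formal power series
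$$S=\phi w^{n+1}/Q=\phi U/f,$$
and scale $\phi$ so that $S(0)=1$.

The series $S'/S=\psi w'+U'/U$ converges on $|t|\le r$, and
$$Q\,\frac{Gw'}{w}=Q\,\frac{S'}S+Q'.$$
If $S'\neq0$, then $\nu_r(QS'/S)\ge\deg Q$. So the norm of $QS'/S$ is attained at a coefficient that $Q'$ does not affect. Thus $|S'/S|_r\le|G/w|_r$. By (9),
$$\log S=\sum_{k\ge1}\alpha_k\frac{t^k}k,\qquad v(\alpha_k)\ge\frac52-\frac k4.\tag{10}$$

The Laurent series $\phi S^{-1}w'=fw'/U$ has $\nu_r\le-13$. Since $\phi=c_0w^{-n-1}+O(1)$, its coefficient of $t^{-j-1}$, for $j\ge0$, is
$$\operatorname{Res}(t^jS^{-1}\phi\,dw)=c_0b_j,$$
where $b_j$ is the coefficient of $w^n$ in $t^jS^{-1}$. Hence
$$v(b_j)-\frac j4<v(b_1)-\frac14\quad\text{for some }j\ge12.\tag{11}$$

*Step 3: Hurwitz series.* Put $u=a_1w$ and $Y=a_1t$. Let $\mathcal H$ be the ring of formal series $\sum y_ku^k/k!$ with all $y_k\in\mathcal O$. It is closed under differentiation and integration. By induction on $j$, if $H\in\mathcal H$ and $H(0)=0$, then $H^j/j!\in\mathcal H$.

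By (7),
$$\frac{d^2Y}{du^2}=Y-1-\frac{6a_3}{a_1^3}Y^2,\qquad Y=u-\frac{u^2}2+\cdots,$$
and $6a_3/a_1^3\in\mathcal O$. Write $Y=\sum y_ku^k/k!$. The equation shows inductively that $Y\in\mathcal H$. Since $Y^2\in2\mathcal H$, it also gives $y_{k+2}\equiv y_k\pmod2$ for $k\ge1$. Therefore every $y_k$ with $k\ge1$ is a unit.

Legendre's formula gives $v(j!)\ge j-\log_2(j+1)$. The $k$-th term in (10) is $\alpha_ka_1^{-k}(k-1)!\cdot Y^k/k!$, and
$$v\big(\alpha_ka_1^{-k}(k-1)!\big)\ge\frac32+\frac k4-\log_2k>\frac14 .$$
So $\log S\in c\mathcal H$ for some $c$ with $v(c)=\frac14$. Exponentiating gives $S^{-1}\in1+c\mathcal H$.

Let $d_j$ be the coefficient of $u^n/n!$ in $Y^jS^{-1}$. Then $b_j=a_1^{n-j}d_j/n!$. We have shown that $d_1$ is a unit and that $v(d_j)\ge v(j!)$. Thus (11) gives
$$\frac j4-\log_2(j+1)\le v(d_j)-\frac{3j}4<-\frac34$$
for some $j\ge12$. But the left side is increasing for $j\ge12$, and $3-\log_213>-\frac34$. This is a contradiction. ∎

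**Proposition 10.** If a dependent lattice $\Gamma$ has area $q/p$ with $4\mid q$ and $p$ odd, then $q\le8p$.

*Proof.* Take $\Omega\subset\Gamma$ of index $p$, and a polar function $\phi$ for $(\Omega,\Gamma)$. The lattice $\frac12\Omega$ has integer area $q/4$. Let $\omega_1,\omega_2$ be a basis of it, and write $T_{\omega_i}^2\phi=\lambda_i^2\phi$. Consider the four functions
$$(1\pm\lambda_1^{-1}T_{\omega_1})(1\pm\lambda_2^{-1}T_{\omega_2})\phi .$$
Since $p$ is odd, $\Gamma\cap\frac12\Omega=\Omega$. The four summands in each function therefore have disjoint sets of poles. So these functions are nonzero, and they are polar for $(\frac12\Omega,\frac12\Gamma)$. Every homomorphism $\frac12\Omega\to\{\pm1\}$ is the multiplier of a quotient of two of them.

For $\mathbb C/\frac12\Omega$ use the model
$$y^2=(x-e_1)(x-e_2)(x-e_3),\qquad x=\wp,$$
scaled so that $|e_1|=1\ge|e_2|,|e_3|$. Here $w'$ and $xw'$ are even series in $t$, so integrating them introduces only odd denominators. Hence $w\in t+t^3\mathcal O[[t]]$ and $\xi\in\mathcal O[[t]]=\mathcal O[[w]]$.

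Suppose $q>8p$. Choose two of the four functions whose quotient has the same multiplier as the meromorphic function $\sqrt{\wp-e_1}$. By (5), we can shift them by elements of $\frac12\Gamma$ to get polar functions $\phi_1,\phi_2$ with $d(\phi_i)\ge3$. The shifts change eigenvalues only by $p$-th roots of unity. Thus
$$(\phi_1/\phi_2)^p=F\sqrt{\wp-e_1}$$
with $F$ elliptic. Let $f_i,G_i$ be the series associated with $\phi_i$. Logarithmic differentiation gives
$$p(G_1-G_2)=\frac{w\,\partial F}F+\frac{wy}{x-e_1}.\tag{12}$$

Let $\mathcal R$ be the ring of quotients of elements of $\mathcal O[[w]]$ whose denominator has nonzero reduction. Reduction is a homomorphism $\mathcal R\to\mathbf k((w))$ commuting with $\partial$. We reduce each term of (12).

If $\|Aw+B\|>1$ in Lemma 5 for $\phi_i$, then $\nu(G_i)\le2$, contradicting Lemma 6. So $\|G_i\|\le1$ and $f_iG_i\in\mathcal O[[w]]$. Since $f_i$ reduces to $t^{-d(\phi_i)}$, the series $G_i$ lies in $\mathcal R$ and reduces to $O(w^3)$.

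The function $F$ is a quotient of linear combinations of the monomials $x^i$ and $x^iy$, whose reductions have distinct pole orders. After multiplication by a constant, $F$ is therefore a unit of $\mathcal R$, with reduction $w^j(1+bw+\cdots)$. In characteristic $2$, it follows that $w\,\partial F/F$ reduces to $j+bw+b^2w^2+O(w^3)$.

Finally, $wy/(x-e_1)\in\mathcal O[[w]]$. It equals $-1-e_1w^2+O(w^4)$, because $\wp=w^{-2}+O(w^2)$.

The coefficients of $w$ and $w^2$ in the reduction of (12) now give $b=0$ and $b^2=e_1$ in $\mathbf k$. This contradicts $|e_1|=1$. ∎

## 5. Proof of Theorem 1(a)

For a lattice $\Omega$, the ultrametric inequality lets us label the half-period values of $\wp$ so that
$$|e_1-e_2|=|e_1-e_3|\ge|e_2-e_3|.$$
Let $\tau$ be a half-period with $\wp(\tau)=e_1$. Define
$$m(\Omega)=v(e_1-e_2),\qquad \delta(\Omega)=v(e_2-e_3)-m(\Omega)\ge0,\qquad \Omega^+=\Omega+\mathbb Z\tau .$$
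These are computed without rescaling $w$, so $m(2\Omega)=m(\Omega)-2$.

**Lemma 11.** Write $\delta=\delta(\Omega)$.

(i) $m(\Omega^+)=m(\Omega)+\min\{\delta,2\}$. Moreover $\delta(\Omega^+)=2-\delta$ if $\delta\le2$, and $\delta(\Omega^+)=2\delta-4$ if $\delta>2$.

(ii) If $\delta\ge2$, then $\mathbb C/\Omega$ has a model (6) with $v(a_1)=\frac12$. In this model, $X$ contains no nonzero torsion point other than possibly $\tau$.

(iii) If $\delta\le2$, then $\mathbb C/\Omega$ has a model (6) with $v(a_3)=\varepsilon$. If also $\delta>0$, it can be chosen with $\nu(w)=2$.

*Proof.* (i) Write $e_1-e_2=\alpha^2$ and $e_1-e_3=\beta^2$. The Weierstrass function of $\Omega^+$ is
$$\wp(w)+\wp(w+\tau)-e_1=\wp+\frac{\alpha^2\beta^2}{\wp-e_1}.$$
Its half-period values are $-2e_1$ and $e_1\pm2\alpha\beta$ (Landen's transformation). Up to sign, their differences are $(\alpha+\beta)^2$, $(\alpha-\beta)^2$ and $4\alpha\beta$.

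The numbers $\alpha/\beta\pm1$ differ by $2$, and their product has valuation $\delta$. Their valuations are therefore $\delta/2,\delta/2$ if $\delta\le2$, and $1,\delta-1$ if $\delta>2$. After subtracting $m(\Omega)$, the three differences have valuations $\delta,\delta,2$ or $2,2\delta-2,2$, respectively. This proves (i).

(ii), (iii) With $\lambda=(e_2-e_3)/(e_1-e_3)$, the $j$-invariant is
$$j=\frac{256(1-\lambda+\lambda^2)^3}{\lambda^2(1-\lambda)^2}.$$
So $v(j)=8-2\delta$ if $\delta>0$, and $v(j)\ge8$ if $\delta=0$.

The curve $y^2+a_1xy+a_3y=x^3$ has
$$j=\frac{\mu(\mu-24)^3}{\mu-27},\qquad \mu=a_1^3/a_3,$$
and every value of $j$ arises from some $\mu\ne27$. This formula gives $v(j)\le0$ if $v(\mu)\le0$, $v(j)=4v(\mu)$ if $0<v(\mu)<3$, and $v(j)\ge12$ otherwise. We may choose any $a_1,a_3$ with $a_1^3/a_3=\mu$, and we do so as follows.

- If $\delta\ge2$, then $v(\mu)\le1$. Take $v(a_1)=\frac12$, so that $v(a_3)\ge\frac12$.
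- If $0<\delta\le2$, then $1\le v(\mu)<2$. Take $a_1=a_3=\sqrt\mu$. Lemma 7 gives $\nu(w)=2$.
- If $\delta=0$, then $v(\mu)\ge2$. Take $v(a_3)=\frac12$, so that $v(a_1)\ge\frac56$.

In the first model $\nu(w)=2$, so the torsion subgroup of $X$ has order at most $2$. Suppose it contains the half-period belonging to $e_2$. That point has $|x|>1$, while the other two half-periods have $|x|\le1$. Then $|e_2-e_3|>|e_1-e_3|$, contrary to the labelling. The same argument excludes $e_3$. ∎

*Proof of Theorem 1(a).* Suppose that $\Lambda$ has density $D\ge12$ and that $\mathcal G(h_n,\Lambda)$ is not a frame. By Lemma 3, $D=q/p$ in lowest terms. The lattice $\Gamma=D\Lambda$ is dependent, and its sublattices of index $p$ have area $q$.

Proposition 10 excludes $4\mid q$. In particular it excludes $D=12$, so $q>12p$. Two cases remain. In each, we use Lemma 4 to obtain a polar function and (5) to bound its excess from below.

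*Case $q\equiv2\pmod4$.* Take any $\Omega\subset\Gamma$ of index $p$. Since $p$ is odd, $\tau\notin\Gamma$.

If $\delta(\Omega)\ge2$, use the model of Lemma 11(ii). Then $\Gamma/\Omega$ meets $X$ only in $0$, and Proposition 9 gives $q\le12p$.

If $\delta(\Omega)<2$, then $0<\delta(\Omega^+)\le2$. The lattice $\Omega^+$ has odd area $q/2$, and it has index $p$ in the dependent lattice $\Gamma+\mathbb Z\tau$. Lemma 11(iii) and Proposition 8, applied to this pair, give $q/2\le6p$.

*Case $q$ odd.* Among the finitely many sublattices $\Omega\subset\Gamma$ of index $p$, choose one maximizing $m(\Omega)$.

If $\delta(\Omega)\le2$, then Lemma 11(iii), Lemma 7 and Proposition 8 give $q\le8p$.

If $\delta(\Omega)>2$, we claim that $\tau\notin\Gamma$. Otherwise $\Omega'=2(\Omega^+)^+$ satisfies $\Omega'\subset\Omega^+\subset\Gamma$ and has area $q$. By Lemma 11(i),
$$m(\Omega')=m(\Omega)+\min\{2\delta(\Omega)-4,\,2\}>m(\Omega),$$
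contradicting maximality. So $\tau\notin\Gamma$, and Lemma 11(ii) and Proposition 9 give $q\le12p$.

Every case contradicts $q>12p$. ∎

## 6. Proof of Theorem 2

Absolute values are now the usual ones. We use the following criterion [6, Theorem 3.3], in the form stated in [9, §2]. The system $\mathcal G_n(a,b)$ fails to be a frame if and only if there are $x\in\mathbb R$ and a nonzero bounded sequence $(c_k)$ with
$$\sum_kc_kh_n(x+aj-k/b)=0\qquad\text{for all }j\in\mathbb Z.\tag{13}$$

Write $h=h_n$ and $R=\sqrt{(n+\frac12)/\pi}$, so that $h''=4\pi^2(x^2-R^2)h$. The function
$$\mathcal E=h'^2-4\pi^2(x^2-R^2)h^2$$
has derivative $-8\pi^2xh^2$ and tends to $0$ at infinity. So it is positive and decreasing on $[0,\infty)$. It follows that $h'\ne0$ on $[R,\infty)$. There $|h|$ is positive, decreasing and convex, and
$$-(\log|h|)'(x)\ge2\pi\sqrt{x^2-R^2}\qquad(x\ge R).\tag{14}$$

*Proof of (a).* The Fourier transform interchanges $a$ and $b$, so we may assume that $\ell:=1/b\ge6\sqrt{(n+1)/\pi}$. Suppose the system is not a frame. By Lemma 3, $ab=p/q$ with $q-p\le n$. Since $p<q/2$, we get $q<2n$, and hence $\frac12-ab\ge\frac1{4n}$. Therefore
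$$\frac\ell2-a\ge\frac{\ell}{4n}\ge\frac1\ell,\qquad \frac\ell2-3R=\frac{\ell^2-36R^2}{2(\ell+6R)}\ge\frac{18}{4\pi\ell}\ge\frac1\ell .$$

Every coset of $a\mathbb Z$ contains a point $y$ with
$$R\le|y|\le\frac\ell2-\frac1\ell.\tag{15}$$
Indeed, choose $a/2\le|y|\le a$ if $a\ge2R$, and choose $y\in[R,R+a]$ otherwise.

For $x\ge\ell/2\ge3R$, the right side of (14) is at least $2\ell$. So any $y$ satisfying (15) has $|h(\ell/2+s)|\le e^{-2\ell s}|h(y)|$ for all $s\ge0$. Since $|h|$ is even,
$$\sum_{k\ne0}|h(y-k\ell)|\le\Big(e^{-2}+2\sum_{k\ge1}e^{-(2k-1)\ell^2}\Big)|h(y)|<\tfrac12|h(y)|.$$

In (13), choose $k_0$ with $|c_{k_0}|>\frac12\sup|c_k|$. Then choose $j$ so that $y=x+aj-k_0\ell$ satisfies (15). The term $k=k_0$ exceeds the sum of all the others in absolute value, a contradiction. ∎

*Proof of (b).* We use the parity obstruction of [7, Corollary 4.3] and locate a point where it occurs. Put $\epsilon=(-1)^{n+1}$ and
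$$F_y(x)=\sum_k\epsilon^kh(x-6ky).$$
Then $F_y(-x)=(-1)^nF_y(x)$ and $F_y(x+6y)=\epsilon F_y(x)$, so $F_y(3y)=0$. If also $F_y(y)=0$, then $F_y$ vanishes on $y+2y\mathbb Z$. By (13), $(a,b)=(2y,\frac1{6y})$ is then a non-frame pair.

Let $y_*$ be a critical point of $h$ between its two largest zeros. Then $y_*<R$, and $y_*/R\to1$ by the classical asymptotics of these zeros [14, §6.32]. The values $h(y_*)$ and $h(R)$ have opposite signs. Both have absolute value at least $|h(2R)|$. For $h(R)$ this follows from monotonicity, and for $h(y_*)$ from
$$4\pi^2R^2h(y_*)^2\ge\mathcal E(y_*)\ge\mathcal E(R)=h'(R)^2\ge h'(2R)^2\ge12\pi^2R^2h(2R)^2 .$$

For large $n$ and $y\in[y_*,R]$, the numbers $|1-6k|y$ with $k\ne0$ are at least $4R$ and are spaced at least $R$ apart. By (14), $F_y(y)=h(y)+o(|h(2R)|)$ uniformly on this interval. So $F_y(y)$ changes sign and vanishes at some $y=(1+o(1))R$. The resulting pair has $ab=\frac13$ and $b=(\frac16+o(1))\sqrt{\pi/n}$. ∎
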